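\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[The inhomogeneous Littlewood problem]{Counterexamples to the Inhomogeneous Littlewood Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shapira proved that almost every pair $(\alpha,\beta)$ satisfies $\liminf |q|\,\|q\alpha-\eta_1\|\,\|q\beta-\eta_2\|=0$ for all targets $(\eta_1,\eta_2)$. It has been asked whether this holds whenever $1,\alpha,\beta$ are linearly independent over $\Q$. We show that it does not, by an explicit example, and that the analogous statement fails in every dimension $n\geq 2$ and for every target with irrational coordinates.
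We also obtain Jarn{\'\i}k-type lower bounds with a nearly optimal approximation constant: the counterexamples form a set of Hausdorff dimension at least $1/4$, and for some of them the set of admissible targets has full dimension.
As a further application we find, for $d\geq3$, a recurrent orbit of the diagonal group in $\SL_d(\R)/\SL_d(\Z)$ which is not dense and lies in no closed orbit of a proper connected subgroup containing the diagonal group.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}
Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer. Littlewood's conjecture states that $\liminf_{q\to\infty} q\,\|q\alpha\|\,\|q\beta\|=0$ for all real $\alpha$ and $\beta$. By a theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL}, the exceptions form a set of Hausdorff dimension zero. In the inhomogeneous problem one asks for which pairs $(\alpha,\beta)$ we have
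\begin{equation}\label{Inhom}
 \liminf_{|q|\to\infty}\ |q|\,\|q\alpha-\eta_1\|\,\|q\beta-\eta_2\|=0\qquad\text{for all }(\eta_1,\eta_2)\in\R^2 .
\end{equation}
Cassels asked whether there is any such pair. Shapira \cite{Shapira} showed that almost every pair satisfies \eqref{Inhom}, and so does every pair which together with $1$ spans a totally real cubic field. Further examples were found by Lindenstrauss and Shapira \cite{LS}.

There is one classical obstruction. Call $\theta\in\R^n$ \emph{totally irrational} if $1,\theta_1,\dots,\theta_n$ are linearly independent over $\Q$. If $(\alpha,\beta)$ is not totally irrational, its multiples lie in a proper closed subgroup of the torus, and \eqref{Inhom} fails by an argument of Khintchine; see \cite[\S1.4]{MoshSurvey}. Moshchevitin came close to showing that there are other obstructions.

\begin{theorem}[\cite{Mosh}; see {\cite[\S1.4]{MoshSurvey}}]
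Let $\psi$ increase to infinity, with $\sup_{x\geq1}\psi(wx)/\psi(x)<\infty$ for every $w\geq1$. Then there are a totally irrational pair $(\alpha,\beta)$ and $\eta_1,\eta_2\in\R$ such that
\[
 \inf_{q\geq1}\ q\,\psi(q)\,\|q\alpha-\eta_1\|\,\|q\beta-\eta_2\|>0 .
\]
\end{theorem}

Whether $\psi$ can be taken constant is stated as an open problem in \cite[\S1.4]{MoshSurvey}; see also the survey \cite{Bugeaud}. We show that it can.

Our construction resembles the method of Weil \cite{Weil} for Jarn{\'\i}k-type inequalities. There the approximation constant is fixed in advance, and a single local condition allows one to pass from one scale to the next without losing it. Iterating this step gives a tree-like collection of sets, and the dimension of its limit set is read off from the density of children. The local condition in \cite{Weil} says that the resonant sets occupy a small proportion of each ball. It is not available here: the targets excluded by the inequalities $q\|q\alpha-\eta_1\|\|q\beta-\eta_2\|\geq c$ with $Q\leq q<2Q$ form sets whose measures add up to about $c\log Q$. Our local step uses a symmetry, which identifies the inequalities at the new scale with inequalities that have already been established.

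\subsection{The main results}
For $\theta,\eta\in\R^n$ define the \emph{approximation constant}
\[
 c(\theta,\eta)=\inf_{q\in\Z}\ |q+\half|\prod_{i=1}^n\|q\theta_i-\eta_i\| .
\]
If $c(\theta,\eta)>0$, then $|q|\prod_i\|q\theta_i-\eta_i\|\geq\frac23c(\theta,\eta)$ for all $q\neq0$. Taking $q=0$ gives the trivial bound
\begin{equation}\label{Trivial}
 c(\theta,\eta)\leq\half\prod_{i=1}^n\|\eta_i\|\leq 2^{-(n+1)} .
\end{equation}

The following example settles the problem.

\begin{theorem}\label{ThmA}
Let
\[
 \alpha=\sum_{k=1,3,5,\dots}2^{-10^k},\qquad \beta=\sum_{k=2,4,6,\dots}2^{-10^k}.
\]
Then $(\alpha,\beta)$ is totally irrational, and for all $q\in\Z$,
\[
 |q+\half|\cdot\big\|q\alpha-\tfrac{1-\alpha}{2}\big\|\cdot\big\|q\beta-\tfrac{1-\beta}{2}\big\|>\tfrac19 .
\]
\end{theorem}

The inequality $c(\theta,\eta)>0$ becomes harder to satisfy as $n$ grows. Nevertheless there are examples in every dimension, and the target can be prescribed.

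\begin{theorem}\label{ThmB}
Let $n\geq2$ and let $\eta\in\R^n$ have irrational coordinates. The vectors $\theta$ with algebraically independent coordinates and $c(\theta,\eta)>0$ are dense in $\R^n$. The supremum of $c(\theta,\eta)$ over these vectors equals $\half\prod_i\|\eta_i\|$.
\end{theorem}

Next we give Jarn{\'\i}k-type lower bounds. They hold for constants arbitrarily close to the bound \eqref{Trivial}. Here $\dim$ denotes Hausdorff dimension.

\begin{theorem}\label{ThmC}
Let $n\geq2$, $0<\e<1$ and $c_\e=(1-\e)2^{-(n+1)}$.
\begin{itemize}
\item[1.] The set of totally irrational $\theta\in\R^n$ such that $c(\theta,\eta)\geq c_\e$ for some $\eta$ has Hausdorff dimension at least $1/4$.
\item[2.] There is a totally irrational $\theta\in\R^n$ such that
\[
 \dim\{\eta\in\R^n: c(\theta,\eta)\geq c_\e\}=n .
\]
\end{itemize}
\end{theorem}

By the first part, the theorem of \cite{EKL} has no analogue for \eqref{Inhom}, even when the rationally dependent pairs are discarded.

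Our last result is dynamical. Let $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$, and let $A\subset G$ be the group of positive diagonal matrices. Call $g\in G$ \emph{generic} if every polynomial with rational coefficients that vanishes at $g$ vanishes on $G$.

\begin{theorem}\label{ThmD}
Let $d\geq3$ and $0<\e<1$. There is a generic $g\in G$ such that
\begin{equation}\label{OddIneq}
 \prod_{l=1}^d|(gv)_l|\geq1-\e\qquad\text{for all $v\in\Z^d$ with odd coordinates,}
\end{equation}
and such that $x=g\Gamma\in G/\Gamma$ has the following properties.
\begin{itemize}
\item[1.] The closure of $Ax$ is nowhere dense.
\item[2.] There are $a_k\in A$ with $a_k\to\infty$ and $a_kx\to x$.
\item[3.] If $F$ is a closed connected subgroup with $A\subset F\neq G$, then $Fx$ is not closed.
\end{itemize}
\end{theorem}

Margulis \cite{Margulis} conjectured that orbit closures of higher rank diagonalizable groups are homogeneous unless there is a rank one factor. Counterexamples were found by Maucourant \cite{Maucourant}, Shapira \cite{Shapira}, Lindenstrauss and Shapira \cite{LS}, and Tomanov \cite{Tomanov}. In those for the action of $A$ on $G/\Gamma$ that are known to us, the orbit accumulates only on finitely many closed orbits of proper subgroups containing $A$. Theorem \ref{ThmD} shows that the accumulation set of a non-dense orbit need not be covered by such closed orbits, since it can contain the point $x$ itself.

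\subsection{Further remarks}
For $n=1$, the symmetry we use is a form of the folding lemma for continued fractions of Mend\`es France \cite{MF} and Shallit \cite{Shallit}; see also \cite{vdPS}. The additional observation is that a fold in one coordinate can be made invisible to all the other coordinates.

Our results say nothing about Littlewood's conjecture itself, which the pair in Theorem \ref{ThmA} trivially satisfies. They are also distinct from the recent counterexamples to the uniform Littlewood conjecture \cite{Schleischitz, NWY, Shulga}, which is a homogeneous statement about an upper limit. We do not know whether the first assertion of Theorem \ref{ThmB} holds for a rational target such as $(\half,\half)$, and we do not claim that the bound $1/4$ is sharp.

\medskip
\emph{Outline of the paper.}
Section \ref{SecAxiom} states the two local conditions, proves that they preserve the approximation constant, and verifies them in two situations. It also collects the tools for passing to the limit. In Section \ref{SecApps} we apply this to lacunary series (Section \ref{SecSeries}), to prescribed targets (Section \ref{SecTarget}), to sets of targets (Section \ref{SecFull}) and to the diagonal action (Section \ref{SecDiag}).

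\section{Folding and the Axiomatic Approach}\label{SecAxiom}

We first explain the local step for a rational pair $(\alpha,\beta)$ with common denominator $D$. Suppose that
\begin{equation}\label{Model}
 |Q|\,|Q\alpha-P_1|\,|Q\beta-P_2|\geq c>0\qquad\text{for all odd }Q,P_1,P_2 .
\end{equation}
For $\alpha=\beta=0$ this holds with $c=1$. Replace $\alpha$ by $\alpha+1/N$, where $N$ is a large multiple of $2D^2$. With $x=Q\alpha-P_1$, the middle factor becomes $|\tilde Q|/N$, where $\tilde Q=Q+Nx$. Now $\tilde Q\equiv Q\pmod{2D}$, so $\tilde Q$ is odd and gives the same two errors as $Q$ for suitable odd $\tilde P_1,\tilde P_2$. Since $\tilde Q-Q=Nx$, there are three possibilities. If $Q$ is small compared with $Nx$, the new product is close to the old product at $Q$. If $\tilde Q$ is small compared with $Nx$, it is close to the old product at $\tilde Q$. If neither is small, it is large. So \eqref{Model} survives with almost the same constant, and we may go on to move $\beta$, then $\alpha$ again, and so on.

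\subsection{The general framework}
Let $e_l$ denote the standard basis vectors of $\R^d$. For $x\in\R^d$ and a nonempty set $Y\subset\R^d$ put
\[
 \Pi(x)=\prod_l|x_l|,\qquad m(Y)=\inf_{x\in Y}\Pi(x).
\]
Given indices $i\neq j$ and numbers $N>0$ and $t\in\R$, the \emph{fold} of $Y$ is
\[
 Y'=\Big\{x+\frac{x_j+t}{N}\,e_i\ :\ x\in Y\Big\}.
\]

\subsection{The conditions and the local step}
Fix $0<\gamma\leq\frac14$ and $c>0$. We consider a reflection condition and a size condition.
\begin{itemize}
\item[{[R]}] For every $x\in Y$ there is $\tilde x\in Y$ with $\tilde x_l=x_l$ for all $l\neq j$ and
\[
 |x_j+t+Nx_i-\tilde x_j|\leq\gamma|\tilde x_j| .
\]
\item[{[S]}] Every $x\in Y$ satisfies
\[
 |t|\leq\gamma N|x_i|\qquad\text{and}\qquad \gamma^2N\,x_i^2\prod_{l\neq i,j}|x_l|\geq c .
\]
\end{itemize}

\begin{theorem}\label{ThmFold}
If $m(Y)\geq c$ and {\rm[R]} and {\rm[S]} hold, then $m(Y')\geq(1-3\gamma)c$.
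\end{theorem}

\begin{proof}
Let $x\in Y$ and let $x'$ be its image in $Y'$. Put $y=x_j+t+Nx_i$ and $T=\prod_{l\neq i,j}|x_l|$. Then $x'_i=y/N$, so
\[
 \Pi(x')=|x_j|\,|y|\,T/N .
\]
By [S], we have $|x_j|+|y|\geq N|x_i|-|t|\geq(1-\gamma)N|x_i|$.

If $|x_j|\leq\gamma N|x_i|$, then $|y|\geq(1-2\gamma)N|x_i|$, and hence
\[
 \Pi(x')\geq(1-2\gamma)\Pi(x)\geq(1-2\gamma)c .
\]
If $|y|\leq\gamma N|x_i|$, then $|x_j|\geq(1-2\gamma)N|x_i|$. The point $\tilde x$ from [R] satisfies $|y|\geq(1-\gamma)|\tilde x_j|$, and hence
\[
 \Pi(x')\geq(1-2\gamma)(1-\gamma)\,|x_i|\,|\tilde x_j|\,T=(1-2\gamma)(1-\gamma)\Pi(\tilde x)\geq(1-3\gamma)c .
\]
In the remaining case both $|x_j|$ and $|y|$ exceed $\gamma N|x_i|$. Then $\Pi(x')\geq\gamma^2Nx_i^2T\geq c$ by [S].
\end{proof}

\subsection{Deriving [R] and [S] from divisibility conditions}

\subsubsection{Odd vectors}
Let $\cO\subset\Z^d$ be the set of vectors all of whose coordinates are odd. Let $E_{ij}$ be the matrix units, and put $u_{ij}(s)=I+sE_{ij}$ for $i\neq j$.

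\begin{proposition}\label{PropOdd}
Let $g\in\SL_d(\R)$ satisfy $m(g\cO)\geq c$, where $0<c\leq1$. Let $i\neq j$, $0<\gamma\leq\frac14$ and $N\in\N$. Suppose that the entries of $Ng^{-1}E_{ji}\,g$ are even integers, and that
\[
 \gamma^2N\,x_i^2\prod_{l\neq i,j}|x_l|\geq1\qquad\text{for all }x\in g\cO .
\]
Then $m(u_{ij}(1/N)g\cO)\geq(1-3\gamma)c$.
\end{proposition}

\begin{proof}
The set $u_{ij}(1/N)g\cO$ is the fold of $Y=g\cO$ with $t=0$, and [S] holds by assumption. The matrix $g^{-1}u_{ji}(N)g$ is integral and congruent to $I$ modulo $2$, so it maps $\cO$ into itself. Thus for $x\in Y$ the point $\tilde x=u_{ji}(N)x$ lies in $Y$. It differs from $x$ only in the coordinate $\tilde x_j=x_j+Nx_i$. This gives [R], and Theorem \ref{ThmFold} applies.
\end{proof}

\subsubsection{A fixed target}

\begin{proposition}\label{PropTarget}
Let $D\in\N$, $\theta\in D^{-1}\Z^n$, $\eta\in\R^n$ and $\rho>0$, and assume that $\|q\theta_l-\eta_l\|\geq\rho$ for all $q\in\Z$ and all $l$. Let $1\leq i\leq n$ and $0<\gamma\leq\frac14$. Let $N$ be a positive multiple of $D^2$ such that
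\begin{equation}\label{TargetCond}
 \gamma^2N\rho^{n+1}\geq1\qquad\text{and}\qquad\dist(N\eta_i+\half,\,D\Z)\leq\gamma/2 .
\end{equation}
Then $\theta'=\theta+e_i/N$ satisfies
\[
 c(\theta',\eta)\geq(1-3\gamma)\,c(\theta,\eta)\qquad\text{and}\qquad\|q\theta'_i-\eta_i\|\geq\frac1{4N}\quad\text{for all }q\in\Z .
\]
\end{proposition}

\begin{proof}
Index the coordinates of $\R^{n+1}$ by $0,\dots,n$, and let
\[
 Y(\theta)=\{(q+\half,\ q\theta-\eta-p): q\in\Z,\ p\in\Z^n\}.
\]
Then $m(Y(\theta))=c(\theta,\eta)\in(0,1]$. The fold of $Y(\theta)$ with $j=0$ and $t=-\half$ is $Y(\theta')$. Every $x\in Y(\theta)$ has $|x_l|\geq\rho$ for $l\geq1$, and $\rho\leq\half$. So the first inequality in \eqref{TargetCond} gives [S] with $c=c(\theta,\eta)$.

Write $N\eta_i+\half=Dr+\delta$ with $r\in\Z$ and $|\delta|\leq\gamma/2$. For $x=(q+\half,q\theta-\eta-p)$ we get
\[
 x_0+t+Nx_i=\tilde q+\half-\delta,\qquad\text{where }\ \tilde q=q+N(q\theta_i-p_i)-Dr .
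\]
Since $D^2$ divides $N$, the number $\tilde q$ is an integer congruent to $q$ modulo $D$. Hence $(\tilde q-q)\theta\in\Z^n$, and $\tilde x=(\tilde q+\half,x_1,\dots,x_n)$ belongs to $Y(\theta)$. As $|\delta|\leq\gamma|\tilde q+\half|$, condition [R] holds. The first claim now follows from Theorem \ref{ThmFold}. The second follows because the $i$-th coordinate of the image of $x$ is $(\tilde q+\half-\delta)/N$.
\end{proof}

\subsection{Passing to the limit}
The functions $\theta\mapsto c(\theta,\eta)$ and $g\mapsto m(g\cO)$ are infima of continuous functions. Lower bounds for them therefore pass to limits. It remains to see that the limits are irrational, and to estimate dimensions.

\subsubsection{Irrationality}
Let $i(k)\in\{1,\dots,n\}$ be congruent to $k$ modulo $n$. Given positive integers $N_1,N_2,\dots$ with $\sum 1/N_k<\infty$, put
\begin{equation}\label{Series}
 \theta^{(k)}=\sum_{l=1}^k\frac{e_{i(l)}}{N_l},\qquad\theta=\sum_{l=1}^\infty\frac{e_{i(l)}}{N_l}.
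\end{equation}

\begin{lemma}\label{LemIrr}
If $N_k$ divides $N_{k+1}$ for all $k$ and $N_{k+1}/N_k\to\infty$, then $\theta$ is totally irrational.
\end{lemma}

\begin{proof}
Suppose that $b\cdot\theta=b_0$ with $b\in\Z^n$ and $b_0\in\Z$. The integers $N_k(b\cdot\theta^{(k)}-b_0)$ are $O(N_k/N_{k+1})$, so they vanish for large $k$. Subtracting consecutive equations gives $b_{i(k)}=0$ for all large $k$. Hence $b=0$.
\end{proof}

In the next lemma, $H$ is either $\R^n$ or $\SL_d(\R)$. Its \emph{elementary subgroups} are $s\mapsto se_i$ in the first case and $s\mapsto u_{ij}(s)$ in the second, and we write the group law multiplicatively in both. A point of $\R^n$ is called generic if its coordinates are algebraically independent.

\begin{lemma}\label{LemGeneric}
Let $\cR\subset H$ be nonempty. Suppose that for every $h\in\cR$ and every elementary subgroup $u$ there are arbitrarily small $s\neq0$ with $u(s)h\in\cR$. Then the generic points form a dense $G_\delta$ subset of the closure $\overline\cR$.
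\end{lemma}

\begin{proof}
By Baire's theorem it suffices to take a polynomial $P$ that does not vanish identically on $H$, and to approximate a given $h\in\cR$ by points of $\cR$ where $P\neq0$. There are elementary subgroups $u_1,\dots,u_r$, with repetitions, such that $(s_1,\dots,s_r)\mapsto u_r(s_r)\cdots u_1(s_1)$ maps $\R^r$ onto $H$. For $\SL_d(\R)$ this is Gaussian elimination. So
\[
 \tilde P(s_1,\dots,s_r)=P\big(u_r(s_r)\cdots u_1(s_1)h\big)
\]
is a nonzero polynomial. For all but finitely many $s_1$, it remains a nonzero polynomial in $s_2,\dots,s_r$. Choose such an $s_1$, as small as we like, with $u_1(s_1)h\in\cR$. Then choose $s_2,\dots,s_r$ one after another in the same way.
\end{proof}

\subsubsection{Tree-like collections}
We use two known dimension estimates. The first goes back to McMullen and Urba\'nski and is the basis of the lower bound in \cite[\S2.4]{Weil}; see also \cite[Lemma 2.5]{KW}.

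\begin{lemma}\label{LemTree}
Let $\cA_0,\cA_1,\dots$ be finite collections of closed cubes in $\R^n$, where $\cA_0$ consists of one cube. Suppose that the cubes of $\cA_k$ have disjoint interiors and diameter at most $d_k$, where $d_k\to0$, and that each cube of $\cA_{k+1}$ lies in a cube of $\cA_k$. Suppose that the cubes of $\cA_{k+1}$ fill a proportion at least $\Delta_k\in(0,1]$ of the volume of each cube of $\cA_k$. Then
\[
 \dim\bigcap_k\bigcup_{B\in\cA_k}B\ \geq\ n-\limsup_{k\to\infty}\frac{\sum_{l=0}^k|\log\Delta_l|}{|\log d_k|}.
\]
\end{lemma}

\begin{lemma}[{\cite[Example 4.6]{Falconer}}]\label{LemFalconer}
Let $C_0\supset C_1\supset\cdots$ be finite unions of disjoint closed intervals whose maximal lengths tend to zero. Suppose that each interval of $C_{k-1}$ contains at least $m_k\geq2$ intervals of $C_k$, and that these are separated by gaps of length at least $\delta_k$, where $0<\delta_{k+1}<\delta_k$. Then
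\[
 \dim\bigcap_kC_k\geq\liminf_{k\to\infty}\frac{\log(m_1\cdots m_{k-1})}{-\log(m_k\delta_k)} .
\]
\end{lemma}

\section{Applications}\label{SecApps}

\subsection{Lacunary series}\label{SecSeries}
Let $n\geq2$, write $\mathbf 1=(1,\dots,1)$, and set $N_l=1$ for $l\leq0$.

\begin{proposition}\label{PropSeries}
Let $N_k\in\N$ and $0<\gamma_k\leq\frac14$ satisfy $3\sum_{k\geq1}\gamma_k<1$. Suppose that for all $k\geq1$,
\begin{equation}\label{SeriesCond}
 2N_{k-1}N_{k-2}\ \text{ divides }\ N_k,\qquad\text{and}\qquad\gamma_k^2N_k\geq N_{k-2}\prod_{l=1}^{k-1}N_l .
\end{equation}
Then the vector $\theta$ in \eqref{Series} is totally irrational, and
\[
 c\Big(\theta,\frac{\mathbf 1-\theta}2\Big)\geq2^{-(n+1)}\Big(1-3\sum_{k\geq1}\gamma_k\Big).
\]
\end{proposition}

\begin{proof}
Since $N_k/N_{k-1}\geq2N_{k-2}\to\infty$, Lemma \ref{LemIrr} shows that $\theta$ is totally irrational.

Index the coordinates of $\R^{n+1}$ by $0,\dots,n$. For $\vartheta\in\R^n$ define $g_\vartheta\in\SL_{n+1}(\R)$ by $g_\vartheta(Q,P)=(Q,Q\vartheta+P)$. Substituting $Q=2q+1$ and $P=2p-\mathbf 1$ shows that
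\[
 m(g_\vartheta\cO)=2^{n+1}\,c\Big(\vartheta,\frac{\mathbf 1-\vartheta}2\Big).
\]
It therefore suffices to prove that
\begin{equation}\label{Induction}
 m(g_{\theta^{(k)}}\cO)\geq\prod_{l=1}^k(1-3\gamma_l)\qquad\text{for all }k\geq0 .
\end{equation}
For $k=0$ this says $m(\cO)\geq1$. Assume \eqref{Induction} for $k-1$, and write $\vartheta=\theta^{(k-1)}$ and $i=i(k)$. We have $g_{\theta^{(k)}}=u_{i0}(1/N_k)g_\vartheta$, and we check the hypotheses of Proposition \ref{PropOdd} with $j=0$.

The denominators of the $n$ coordinates of $\vartheta$ divide $N_{k-1},\dots,N_{k-n}$, taken in a suitable order. The denominator of $\vartheta_i$ divides $N_{k-n}$, and hence $N_{k-2}$. The matrix $g_\vartheta^{-1}E_{0i}\,g_\vartheta$ acts by
\[
 (Q,P)\mapsto(Q\vartheta_i+P_i)\cdot(1,-\vartheta).
\]
Its entries thus lie in $(N_{k-1}N_{k-2})^{-1}\Z$, and become even integers when multiplied by $N_k$.

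Now let $x\in g_\vartheta\cO$. By the induction hypothesis no coordinate of $x$ vanishes. So $|x_l|$ is at least the reciprocal of the denominator of $\vartheta_l$, for $1\leq l\leq n$. This gives
\[
 x_i^2\prod_{l\neq0,i}|x_l|\geq\Big(N_{k-2}\prod_{l=1}^{k-1}N_l\Big)^{-1}\geq\frac1{\gamma_k^2N_k}.
\]
Proposition \ref{PropOdd} now yields \eqref{Induction} for $k$.
\end{proof}

\subsubsection{Proof of Theorem \ref{ThmA}}
Take $n=2$ and $N_k=2^{10^k}$ for $k\geq1$, so that $\theta=(\alpha,\beta)$. The divisibility in \eqref{SeriesCond} is clear. For $k\geq2$ we have $N_{k-2}\prod_{l<k}N_l\leq N_k^{1/2}$. So we may take $\gamma_1=2^{-5}$ and $\gamma_k=N_k^{-1/4}$ for $k\geq2$. Then $3\sum\gamma_k<\frac1{10}$, and Proposition \ref{PropSeries} gives the lower bound $\frac9{80}>\frac19$. \qed

\subsubsection{Proof of Theorem \ref{ThmC}, part 1}
Let $M$ be a large perfect square, and put
\[
 M_k=M^{3^k},\qquad m_k=M_k^{1/2},\qquad\gamma_k=2^{-k}\e/3 .
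\]
We construct a tree of sequences $(N_k)$ with $M_k\leq N_k\leq2M_k$. Suppose that $N_1,\dots,N_{k-1}$ have been chosen. Divide $[M_k,2M_k]$ into $2m_k$ intervals of length $m_k/2$ and keep every second one. For large $M$,
\[
 2N_{k-1}N_{k-2}\leq8M_k^{4/9}\leq m_k/2 ,
\]
so each interval that we kept contains a multiple of $2N_{k-1}N_{k-2}$. Select one such multiple from each of them. These are the $m_k$ admissible values of $N_k$.

Along every branch we have $N_{k-2}\prod_{l<k}N_l\leq2^kM_k^{1/9+1/2}$. So \eqref{SeriesCond} holds for all $k$ if $M$ is large in terms of $\e$. By Proposition \ref{PropSeries}, each branch gives a totally irrational $\theta$ with $c(\theta,(\mathbf 1-\theta)/2)\geq c_\e$.

The map $\theta\mapsto\theta_1+\dots+\theta_n$ is Lipschitz. It therefore suffices to bound from below the dimension of the set of sums $\sum_k1/N_k$ over all branches. This set is $\bigcap_kC_k$, where $C_k$ is the union of the intervals
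\[
 \Big[\,\sum_{l\leq k}\frac1{N_l},\ \sum_{l\leq k}\frac1{N_l}+\frac2{M_{k+1}}\,\Big]
\]
over all admissible $N_1,\dots,N_k$. These intervals are nested, because $1/M_k+2/M_{k+1}\leq2/M_k$. Two admissible values of $N_k$ with the same predecessors differ by at least $m_k/2$, so their reciprocals differ by at least $1/(8m_kM_k)$. As $M_{k+1}=M_k^3$, the gaps between the corresponding intervals are at least $\delta_k=1/(16m_kM_k)$. By Lemma \ref{LemFalconer},
\[
 \dim\bigcap_kC_k\geq\lim_{k\to\infty}\frac{\frac14(3^k-3)\log M}{3^k\log M+\log16}=\frac14 .
\]
This proves the first part of Theorem \ref{ThmC}. \qed

\subsection{Prescribed targets}\label{SecTarget}
We prove Theorem \ref{ThmB}. Let $\theta\in\Q^n$ have common denominator $D$. Since the $\eta_l$ are irrational, $\rho=\min_l\dist(\eta_l,D^{-1}\Z)$ is positive. We have $\|q\theta_l-\eta_l\|\geq\rho$ for all $q$ and $l$, and in particular $c(\theta,\eta)>0$.

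For $0<c_0<\half\prod_i\|\eta_i\|$ let
\[
 \cR(c_0)=\{\theta\in\Q^n: c(\theta,\eta)>c_0\}.
\]
This set contains $0$, because $c(0,\eta)=\half\prod_i\|\eta_i\|$. Let $\theta\in\cR(c_0)$, with $D$ and $\rho$ as above, and let $1\leq i\leq n$. Choose $0<\gamma\leq\frac14$ with $(1-3\gamma)c(\theta,\eta)>c_0$. Since $D\eta_i$ is irrational, there are infinitely many $k\in\N$ with
\[
 \Big\|kD\eta_i+\frac1{2D}\Big\|\leq\frac\gamma{2D}.
\]
For each sufficiently large such $k$, the integer $N=kD^2$ satisfies \eqref{TargetCond}. Then $\theta+e_i/N\in\cR(c_0)$ by Proposition \ref{PropTarget}.

By Lemma \ref{LemGeneric}, every point of $\cR(c_0)$ is a limit of generic points of $\overline{\cR(c_0)}$. These points satisfy $c(\theta,\eta)\geq c_0$. Every rational vector lies in $\cR(c_0)$ for small $c_0$, which proves the density. Letting $c_0$ tend to $\half\prod_i\|\eta_i\|$ and using \eqref{Trivial} proves the second assertion. \qed

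\subsection{Sets of targets of full dimension}\label{SecFull}
We prove the second part of Theorem \ref{ThmC}. Here the tree-like collection lies in the space of targets.

Let $\gamma_0$ be a power of $\half$ with $(2n+3)\gamma_0\leq\e$, and put $\gamma_k=2^{-k}\gamma_0$. Let $N_0=1$ and $N_k=2^{(k+k_0)!}$ for $k\geq1$, where $k_0$ is so large that
\begin{equation}\label{Growth}
 \gamma_k^2N_k\geq(4N_{k-1})^{n+1}\qquad\text{for all }k\geq1 .
\end{equation}
In particular $N_{k-1}^2$ divides $N_k$. The vector $\theta$ in \eqref{Series} is totally irrational by Lemma \ref{LemIrr}.

\subsubsection{The tree-like collection}
Let $\cA_0$ consist of the dyadic cube $[\half-\gamma_0,\half]^n$. For $k\geq1$, obtain $\cA_{2k-1}$ by dividing every cube of $\cA_{2k-2}$ into dyadic cubes of side $N_{k-1}/N_k$.

On a cube of $\cA_{2k-1}$, the number $N_k\eta_{i(k)}$ ranges over an interval $[(r-1)N_{k-1},\,rN_{k-1}]$ with $r\in\Z$. Divide this cube into dyadic cubes of side $\gamma_k/(2N_k)$, and keep those on which
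\begin{equation}\label{Children}
 0\leq N_k\eta_{i(k)}+\half-rN_{k-1}\leq\gamma_k/2 .
\end{equation}
The cubes that we keep form $\cA_{2k}$. By \eqref{Growth} the side lengths decrease, so the construction is well defined. Let $A_\infty$ be the limit set.

The densities of children are $\Delta_{2k-2}=1$ and $\Delta_{2k-1}=\gamma_k/(2N_{k-1})$. Hence, as $k\to\infty$,
\[
 \sum_{l=0}^{2k}|\log\Delta_l|=O(k^2+\log N_{k-1})=o(\log N_k).
\]
On the other hand, $|\log d_{2k-1}|$ and $|\log d_{2k}|$ are both asymptotic to $\log N_k$. Lemma \ref{LemTree} gives $\dim A_\infty=n$.

\subsubsection{The approximation constant}
Let $\eta\in A_\infty$. We claim that for all $k\geq0$,
\[
 c(\theta^{(k)},\eta)\geq2^{-(n+1)}(1-2\gamma_0)^n\prod_{l=1}^k(1-3\gamma_l),\qquad\inf_{q\in\Z}\min_l\|q\theta^{(k)}_l-\eta_l\|\geq\frac1{4N_k}.
\]
For $k=0$ this follows from the choice of $\cA_0$. The step from $k-1$ to $k$ is Proposition \ref{PropTarget} with $D=N_{k-1}$, $\rho=1/(4N_{k-1})$, $i=i(k)$, $\gamma=\gamma_k$ and $N=N_k$. Its conditions \eqref{TargetCond} follow from \eqref{Growth} and \eqref{Children}. Letting $k\to\infty$, we obtain
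\[
 c(\theta,\eta)\geq2^{-(n+1)}\big(1-(2n+3)\gamma_0\big)\geq c_\e .
\]
This finishes the proof of Theorem \ref{ThmC}. \qed

\subsection{The diagonal action on the space of lattices}\label{SecDiag}
We prove Theorem \ref{ThmD}. Let
\[
 \cR=\{g\in\SL_d(\Q): m(g\cO)>1-\e\},
\]
which contains the identity, and let $K$ be its closure in $G$. Every $g\in K$ satisfies \eqref{OddIneq}.

Let $g\in\cR$ have common denominator $D$. The coordinates of the points of $g\cO$ are nonzero multiples of $1/D$. Choose $N(g)\in\N$ such that all the matrices $N(g)g^{-1}E_{ji}\,g$ have even integer entries. Apply Proposition \ref{PropOdd} with $c=\min\{1,m(g\cO)\}$ and with $\gamma$ so small that $(1-3\gamma)c>1-\e$. It shows that for all $i\neq j$,
\begin{equation}\label{Stay}
 u_{ij}(1/N)g\in\cR\qquad\text{for every sufficiently large multiple $N$ of $N(g)$.}
\end{equation}
By Lemma \ref{LemGeneric}, the generic points form a dense $G_\delta$ subset of $K$.

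\subsubsection{Recurrence}
Put $a_N=\mathrm{diag}(N,N^{-1},1,\dots,1)$. Let $w$ and $w_N$ be the block diagonal matrices with upper left blocks
\[
 \begin{pmatrix}0&1\\-1&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&1\\-1&1/N\end{pmatrix}
\]
respectively, and with lower right block $I_{d-2}$. Then $a_Nu_{12}(1/N)u_{21}(-N)=w_N$.

Let $g\in\cR$, let $N$ be as in \eqref{Stay}, and put $g_N=u_{12}(1/N)g$. Since $g^{-1}u_{21}(-N)g\in\Gamma$, we have
\[
 a_Ng_N\Gamma=w_Ng\Gamma .
\]
As $N\to\infty$, we have $g_N\to g$, and both $a_Ng_N\Gamma$ and $wg_N\Gamma$ tend to $wg\Gamma$. Fix a metric on $G/\Gamma$ that induces its topology. We have shown that for each $k$ the relatively open set
\[
 V_k=\{h\in K:\ \dist(a_Nh\Gamma,\,wh\Gamma)<1/k\ \text{ for some }N\geq k\}
\]
is dense in $K$. By Baire's theorem there is a generic $g\in\bigcap_kV_k$. Fix such a $g$ from now on, and put $x=g\Gamma$.

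For $z\in G/\Gamma$ let $\omega(z)$ be the set of limits of sequences $a_kz$, where $a_k\to\infty$ in $A$. It is closed and $A$-invariant. By construction $wx\in\omega(x)$, and hence $\omega(wx)\subset\omega(x)$. Since $w$ normalizes $A$, we have $\omega(wx)=w\,\omega(x)$. So $\omega(x)$ is mapped into itself by $w$, and $x=w^3(wx)\in\omega(x)$. This is property 2.

\subsubsection{Non-density}
For $v_0\in\{0,1\}^d$, let $W(v_0)$ be the set of $h\in G$ such that $\Pi(hv)<1-\e$ for some $v\in v_0+2\Z^d$. This set is open. It is also dense. Indeed, the directions of the vectors in $v_0+2\Z^d$ are dense in the sphere, so given $h$ we can choose $v$ such that an arbitrarily small rotation moves $hv$ into a coordinate hyperplane.

The intersection $W$ of the sets $W(v_0)$ is therefore open and dense. It is invariant under $A$ on the left and under $\Gamma$ on the right. By \eqref{OddIneq} it does not contain $g$. So $Ax$ misses the open dense set $W/\Gamma$, which is property 1.

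\subsubsection{Closed orbits}
Suppose that $Fx$ is closed, where $F$ is closed and connected and $A\subset F\neq G$. Then the orbit map $F/(F\cap g\Gamma g^{-1})\to Fx$ is a homeomorphism. So for the sequence $a_k$ from property 2 there are $f_k\in F$ with $f_k\to I$ and $a_kx=f_kx$. The elements $f_k^{-1}a_k$ of $F\cap g\Gamma g^{-1}$ tend to infinity. Hence $g\sigma g^{-1}\in F$ for some non-scalar $\sigma\in\Gamma$.

The Lie algebra $\mathfrak f$ of $F$ contains that of $A$. It is therefore spanned by the traceless diagonal matrices and some of the off-diagonal matrix units. As $F\neq G$, there are $i\neq j$ with $E_{ij}\notin\mathfrak f$. The sum of $\mathfrak f$ and the scalar matrices is closed under multiplication, since $E_{rs}E_{st}=[E_{rs},E_{st}]$ for distinct $r,s,t$. This sum thus contains $F$, and we conclude that
\[
 (g\sigma g^{-1})_{ij}=0 .
\]
On $G$, the function $h\mapsto(h\sigma h^{-1})_{ij}$ is a polynomial with integer coefficients. It does not vanish identically. To see this, take $v$ such that $v$ and $\sigma v$ are linearly independent, and take $h\in G$ with $hv\in\R e_j$ and $h\sigma v\in\R e_i$. This contradicts the genericity of $g$. Property 3 follows, and the proof of Theorem \ref{ThmD} is complete. \qed

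\end{document}
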